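\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{THEOREM}{Theorem}

\newcommand{\Spsp}{\Sigma\Pi\Sigma\Pi}
\newcommand{\Sps}{\Sigma\Pi\Sigma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\blk}{\mathrm{blk}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Learn}{\mathsf{Learn}}

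\title{Polynomial-Time Reconstruction of Multilinear Depth-4 Circuits\\ with Bounded Top Fan-in}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that multilinear depth-$4$ circuits with constant top fan-in (multilinear $\Spsp(k)$ circuits) can be reconstructed in polynomial time over every field. Given black-box access to an $n$-variate polynomial computed by such a circuit of size $s$, we obtain:
\begin{enumerate}
\item \emph{Proper learning for constant $k$.} In time $\poly(n,s)$ we output an equivalent multilinear $\Spsp(k)$ circuit of size $\poly(n,s)$ over the same field. The algorithm is deterministic, given the ability to find roots of univariate polynomials of degree at most $k$. In particular, it runs in deterministic polynomial time over $\Q$.
\item \emph{Learning for growing $k$.} In randomized time $(nsk)^{O(k^4)}$ we output an equivalent multilinear $\Spsp$ circuit, whose top fan-in may exceed $k$.
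\end{enumerate}
Polynomial time was previously known only for $k\le2$ \cite{GKL12,Vol17}. For $k\ge3$ the best algorithm \cite{BSV20} took time quasi-polynomial in $n$, $s$ and the size of the field, produced a circuit of quasi-polynomial size, and did not apply to infinite fields.
\end{abstract}

\section{Introduction}

An \emph{arithmetic circuit} builds a polynomial from variables and field constants by additions and multiplications. In the \emph{reconstruction} problem the circuit is hidden, we may evaluate its polynomial at points of our choice, and we must find a small circuit for the same polynomial. Circuits of depth $2$ compute sparse polynomials, and these can be reconstructed efficiently \cite{KS01}. Circuits of depth $4$ already simulate general circuits in subexponential size \cite{AV08}. Worst-case algorithms have therefore been sought for subclasses of depth $3$ and $4$, usually with a bound on the fan-in of the top gate. This paper treats the multilinear subclass of depth $4$.

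\paragraph{The Circuit Class}
A \emph{multilinear $\Spsp(k)$ circuit} computes a polynomial
\[
f=T_1+\dots+T_{k'},\qquad T_i=\prod_j P_{i,j},\qquad k'\le k,
\]
where the $P_{i,j}$ are multilinear polynomials written as sums of monomials, and the factors of each $T_i$ have disjoint sets of variables. If the circuit has size $s$, then each $P_{i,j}$ has at most $s$ monomials. The $T_i$ themselves may have exponentially many. Each $T_i$ partitions the variables in its own way, and these partitions are not given. The class contains the sparse multilinear polynomials, the multilinear $\Sps(k)$ circuits, and the tensors of rank at most $k$.

\paragraph{Proper Learning}
As in earlier work on this class, we call an algorithm \emph{proper} if its output is again a multilinear $\Spsp(k)$ circuit with the same $k$. The output may be larger than the hidden circuit.

Gupta, Kayal and Lokam \cite{GKL12} gave a proper polynomial-time algorithm for $k=2$ and asked about larger $k$. Bhargava, Saraf and Volkovich \cite{BSV20} handled every constant $k$, but with running time quasi-polynomial in $n,s,|\F|$ and with output of quasi-polynomial size. Deterministic identity testing for the class has been known to take polynomial time since 2011 \cite{SV18}. To our knowledge, already for $k=3$, no polynomial-time reconstruction algorithm was known over any field.

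\subsection{Connection to Low-Rank Tensors}

Our starting point is a later paper of Bhargava, Saraf and Volkovich \cite{BSV21}, which learns constant-rank tensors and multilinear $\Sps(k)$ circuits over large fields. It uses two strategies.
\begin{itemize}
\item Keep constantly many variables alive, decompose the resulting small instance algebraically, and extend the decomposition to black boxes for subcircuits.
\item Learn a few factors, use them to annihilate a gate, learn the smaller circuit recursively, and compare it with the hidden one by a rank bound.
\end{itemize}
Neither strategy works by itself at depth $4$, because one sparse factor can contain all the variables and look arbitrary on every small set of them. We show that when the first strategy fails, the circuit has a structure that lets us carry out the second.

\begin{THEOREM}[Informal]
For every constant $k$ and every field, multilinear $\Spsp(k)$ circuits can be properly learned in polynomial time.
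\end{THEOREM}

\subsection{Our results}

Running time counts field operations, black-box queries, and calls to a procedure that finds the roots in the field of a univariate polynomial of degree at most $k$. If $\F$ is a small finite field, we make the usual assumption that queries may come from an extension of polynomial size. The output is always over $\F$. We assume $n,s\ge2$.

\begin{theorem}[Proper learning of multilinear $\Spsp(k)$ circuits]\label{thm:main}
For every $k$ there is a constant $c=2^{O(2^k)}$ such that the following holds over every field $\F$. There is a deterministic algorithm that, given $n$, $s$ and black-box access to a polynomial $f\in\F[x_1,\dots,x_n]$ computed by a multilinear $\Spsp(k)$ circuit of size $s$, runs in time $(ns)^c$ and outputs a multilinear $\Spsp(k)$ circuit over $\F$ of size at most $(ns)^c$ that computes $f$.
\end{theorem}

\begin{corollary}[Bit complexity]\label{cor:bits}
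For constant $k$, multilinear $\Spsp(k)$ circuits of size $s$ can be properly learned
\begin{enumerate}
\item over $\Q$, deterministically with $\poly(n,s,b)$ bit operations, where $b$ bounds the bit length of the constants in the hidden circuit;
\item over $\F_q$ of characteristic $p$, with $\poly(n,s,\log q)$ bit operations using randomness, or deterministically with $\poly(n,s,p,\log q)$ bit operations.
\end{enumerate}
\end{corollary}

We have not optimized $c$, and we do not claim that the output has minimum size. The exponent becomes polynomial in $k$ if the top fan-in of the output may grow.

\begin{theorem}[Growing top fan-in]\label{thm:growing}
Over every field $\F$ there is a randomized algorithm that, given $n,s,k$ and black-box access to a polynomial $f$ computed by a multilinear $\Spsp(k)$ circuit of size $s$, runs in time $(nsk)^{O(k^4)}$ and with probability at least $0.9$ outputs a multilinear $\Spsp$ circuit over $\F$ that computes $f$.
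\end{theorem}

For $s=\poly(n)$ and polylogarithmic $k$, this is quasi-polynomial time.

\paragraph{Deterministic vs Randomized Algorithms}
Root finding is the only step of Theorem~\ref{thm:main} for which one might want randomness. It cannot be avoided: proper learning for $k=2$ already extracts square roots (see \cite{Vol16,Vol17} and Remark~\ref{rem:sqrt}).

\subsection{Related/Previous Work}

The closest results are \cite{GKL12}, its deterministic version by Volkovich \cite{Vol17}, and \cite{BSV20}. Theorem~\ref{thm:main} improves \cite{BSV20} in running time, in output size, and in the dependence on the field. Identity testing for the class was done in quasi-polynomial time by Karnin, Mukhopadhyay, Shpilka and Volkovich \cite{KMSV13}, and in polynomial time by Saraf and Volkovich \cite{SV18}. We use both the hitting sets and the \emph{sparsity bound} of \cite{SV18}. The latter takes the place of the depth-$3$ rank bounds.

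Multilinear $\Sps(k)$ circuits were learned over small fields by Karnin and Shpilka \cite{KS09} and over large fields in \cite{BSV21}. Peleg, Shpilka and Volk \cite{PSV24} made the algorithm fixed-parameter tractable, with a tower-type dependence on $k$. They also repaired a statement about uniqueness of clusterings that was used in \cite{KS09,BSV21}. We do not use that statement. Bhargava and Shringi \cite{BS25} gave a faster deterministic algorithm for tensors.

Several of our tools are borrowed. Finding a depth-$3$ circuit inside a multilinear depth-$4$ circuit is an idea of \cite{KMSV13}. We decompose a small tensor by simultaneous diagonalization, as in Jennrich's algorithm \cite{Har70,LRA93}. We label its summands consistently by working on lines through a fixed point, as Kaltofen and Trager \cite{KT90} do for factors. Our search over prefixes of monomials resembles those of \cite{GL89,KM93}, and our factoring routine follows Shpilka and Volkovich \cite{ShV10}. The main new ingredients are the dichotomy behind Lemma~\ref{lem:few} and the isolation argument of Section~\ref{sec:covered}.

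\paragraph{Other Results}
General $\Sps(k)$ circuits can be learned in quasi-polynomial time over $\mathbb R$, $\mathbb C$ and finite fields of large characteristic, by work of Saraf, Shringi and Varadarajan \cite{SSV25} that builds on \cite{Sin16,SS25}. At depth $4$ there are algorithms for sums of powers, either under non-degeneracy assumptions \cite{GKS20} or for high powers \cite{ST26,KST26}. These results do not cover multilinear $\Spsp(k)$ circuits.

\section{Proof Overview}

Call the $T_i$ \emph{gates} and their irreducible factors \emph{blocks}. The algorithm is recursive in $k$. After dividing out the sparse factors of $f$, we may assume that no block is common to all gates. Now take a maximal set $B$ of variables such that no block of any gate contains two of them. The algorithm depends on whether $B$ is large or small.

\subsection{Spread circuits}
Suppose $|B|\ge3k^2$. As a polynomial in $B$, each gate is a product of univariate linear functions whose coefficients depend on the other variables. So $f$ is a tensor of rank at most $k$. After we discard some variables of $B$, the gates fall into at least two classes, each class sums to a rank-one tensor, and different classes differ in many modes. The class sums can then be read off from the eigenvectors of a pair of small matrices of derivatives of $f$. This gives a black box for a proper subcircuit, and we recurse on it and on its complement.

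\subsection{Covered circuits}
Suppose $|B|<3k^2$. By maximality, at most $t=3k^3$ blocks, taken from various gates, cover all the variables. An example is $\prod_j(x_j+1)+P$, where $P$ is sparse, irreducible, and involves every variable.

Fix a set $Z$ of variables and extract from $f$ the coefficient of a monomial in $Z$. A gate contributes to this coefficient only if each of its blocks has a matching monomial. Each covering block has at most $s$ monomials. Hence \emph{for all but $s^t$ monomials in $Z$, the coefficient is computed by a circuit with fewer than $k$ gates}.

\paragraph{Learning a circuit of large top fan-in:}
We branch on $x_1,x_2,\dots$ in order, and stop a branch when the recursive algorithm succeeds on the current coefficient. The resulting tree has width at most $2s^t$. Its leaves give a multilinear depth-$4$ circuit for $f$ of polynomial size. This is enough for Theorem~\ref{thm:growing}.

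\paragraph{Learning one gate exactly:}
To keep the top fan-in at $k$ we need more. If two hidden gates have almost the same blocks, we merge them and recurse. If $f$ is sparse, we output it as one gate. Otherwise some leaf contains a product with many monomials. By the sparsity bound, most of its factors are pieces of blocks of one hidden gate, say $T_1$.

These pieces supply more than $s^t$ monomials whose coefficient in $T_1$ is nonzero, so one of these monomials annihilates another gate. The difficulty is that extracting a coefficient can make distant gates close, and then the recursive algorithm need not tell them apart. A halving argument selects the pieces so that $T_1$ stays far from every other surviving gate. The recursion then reveals the coefficient of $T_1$ exactly. We do this three times, touching disjoint sets of blocks, and recover $T_1$ by majority vote. Finally we subtract $T_1$ and recurse.

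\section{Notations and Preliminaries}

Let $X$ be a set of at most $n$ variables. Throughout, $s\ge\max\{n,k,2\}$; increasing $s$ to this value does not affect the theorems. We compute in a field $\E$. It equals $\F$ if $\F$ has enough elements for the interpolations and hitting sets below, and otherwise it is a finite extension of polynomial size. We assume that distinct elements of $\E$ can be listed as needed.

\subsection{Polynomials}

Write $\var(g)$ for the set of variables of $g$ and $\|g\|$ for its number of monomials. We call $g$ \emph{$s$-sparse} if $\|g\|\le s$. Fix a monomial order. The \emph{blocks} of a nonzero multilinear polynomial $g$ are its monic irreducible factors. They have disjoint sets of variables, so $\|g\|$ is the product of their sparsities. Let $\blk(g,x)$ be the block containing $x$, or $1$ if $x\notin\var(g)$.

\begin{definition}[Weight and distance]
The \emph{weight} of a nonzero multilinear $g$ is $w(g)=\log_s\|g\|$, the sum of the weights of its blocks. Let $\delta(g,h)$ be the total weight of the blocks of $g$ that do not divide $h$, and let $\Delta(g,h)=\max\{\delta(g,h),\delta(h,g)\}$.
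\end{definition}

A \emph{pattern} on $Z\subseteq X$ is a vector $\rho\in\{0,1\}^Z$. For multilinear $g$, define the polynomials $g[\rho]$ in the variables $X\setminus Z$ by
\[
g=\sum_{\rho\in\{0,1\}^Z}x^\rho\,g[\rho].
\]
We say that $\rho$ \emph{kills} $g$ if $g[\rho]=0$, and that it \emph{touches} a block $P$ if $Z\cap\var(P)\neq\emptyset$. For a block $P$, the notation $P[\rho]$ refers to the restriction of $\rho$ to $Z\cap\var(P)$. The following is immediate from the disjointness of blocks.

\begin{observation}\label{obs:pattern}
Let $T$ be nonzero and multilinear, and let $\rho$ be a pattern on $Z$. Then $T[\rho]\ne0$ if and only if $\rho$ is zero on $Z\setminus\var(T)$ and $P[\rho]\neq0$ for every block $P$ of $T$. In that case $T[\rho]$ is a constant times $\prod_PP[\rho]$, and therefore:
\begin{enumerate}
\item Every untouched block of $T$ is a block of $T[\rho]$.
\item Every block of $T[\rho]$ divides $P[\rho]$ for a unique block $P$ of $T$, and its variables lie in $\var(P)$. The blocks arising from one $P$ have total weight at most $w(P)$.
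\end{enumerate}
\end{observation}

One query to $g[\rho]$ can be answered with $n+1$ queries to $g$. Substitute $0$ for the variables where $\rho$ is $0$, and a new variable $\tau$ for the $m$ variables where $\rho$ is $1$. By multilinearity, $g[\rho]$ is the coefficient of $\tau^m$, which we interpolate.

If $g$ is defined over $\F$, then its blocks over $\E$ are defined over $\F$ too, because each is proportional to some $g[\rho]$.

\subsection{Depth-4 Circuits}

A \emph{gate} is a nonzero multilinear polynomial, given as a constant and a list of blocks. A \emph{circuit} is a sum of gates. It is \emph{minimal} if no nonempty set of its gates sums to zero, and \emph{simple} if no block is common to all gates. Let $\M(k,s)$ be the class of polynomials computed by circuits over $\F$ with at most $k$ gates and $s$-sparse blocks. It contains every polynomial with a multilinear $\Spsp(k)$ circuit of size $s$, and each of its members has such a circuit of size $O(kn^2s)$. The class is closed under $g\mapsto g[\rho]$. In identity tests we also use the same class over $\E$.

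\subsubsection{Existing Algorithms}

A \emph{hitting set} for a class contains a non-root of every nonzero member.

\begin{theorem}[\cite{SV18,KS01}]\label{thm:hit}
For $S\ge s$, a hitting set for $\M(k,S)$ can be constructed in time $S^{O(k^3)}$. A hitting set for the $m$-sparse $n$-variate polynomials of degree at most $d$ can be constructed in time $\poly(n,m,d)$.
\end{theorem}

The next lemma is essentially from \cite{ShV10}. We include a proof for the form we need.

\begin{lemma}\label{lem:factor}
Let $S\ge s$. Given a black box for a nonzero $g\in\M(k,S)$, we can list all $s$-sparse blocks of $g$ in time $S^{O(k^6)}$. If $G$ is their product, we also obtain a black box for $g/G$, which lies in $\M(k,S)$ as a polynomial in $X\setminus\var(G)$.
\end{lemma}

\begin{proof}
Find $a$ with $g(a)\ne0$. Let $g_j$ be the polynomial in $x_1,\dots,x_j$ obtained by fixing the other variables to $a$. The \emph{parts} of $g_j$ are the variable sets of its blocks, together with the singletons of its absent variables. A set $Y$ is a union of parts exactly when
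\[
g(a)\cdot g_j=g_j|_{Y=a}\cdot g_j|_{Y^c=a}.
\]
This is an identity test for $\M(k^2+k,S)$. Every part of $g_j$ that avoids $x_j$ is a part of $g_{j-1}$. So the parts of $g_j$ are the parts of $g_{j-1}$ that pass the test, and one more part containing all remaining variables. Iterating over $j$ gives the parts of $g$.

For a part $Y$, the polynomial $h=g|_{Y^c=a}$ is constant or proportional to the block on $Y$. For $j=1,2,\dots$, use identity tests to list the patterns $\rho$ on the first $j$ variables of $Y$ with $h[\rho]\ne0$, by extending the previous list. Each list has at most $\|h\|$ members. If some list has more than $s$, the block is not $s$-sparse. Otherwise the last list gives all monomials of $h$ and their coefficients.

Finally, $g/G=g[\rho]$, where $\rho$ is the pattern on $\var(G)$ of the leading monomial of $G$.
\end{proof}

\subsubsection{Structural Results}

\begin{theorem}[Sparsity bound \cite{SV18}]\label{thm:sparsity}
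There is a positive integer $\gamma=\gamma_k=O(k^2)$ with the following property. Let $S\ge s$, and let $F_1+\dots+F_m=0$, where $2\le m\le2k$ and the $F_i$ are gates with $S$-sparse blocks. If no block is common to all $F_i$ and no nonempty proper subset of the $F_i$ sums to zero, then $\|F_i\|\le S^{\gamma}$ for all $i$.
\end{theorem}

\begin{lemma}\label{lem:match}
Let $S\ge s$ and $\sum_iT_i=\sum_jU_j$, where each side has at most $k$ gates with $S$-sparse blocks and the right side is minimal. Put $D=\gamma\log_sS$.
\begin{enumerate}
\item For every $j$ there is an $i$ with $\Delta(U_j,T_i)\le D$.
\item If $\Delta(T_1,T_i)>D$ for all $i\neq1$, then $T_1$ is the sum of a subset of the $U_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition the terms $T_i$ and $-U_j$ into inclusion-minimal groups with sum zero. Divide each group by its common blocks and apply Theorem~\ref{thm:sparsity}. Any two terms of a group are then at distance at most $D$. By minimality, the group containing $-U_j$ contains some $T_i$, which proves (1). In (2), the group containing $T_1$ contains no other $T_i$.
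\end{proof}

We now state the dichotomy that drives the algorithm.

\begin{definition}
Let $C=T_1+\dots+T_k$ and $\var(C)=\bigcup_i\var(T_i)$. A set $B\subseteq\var(C)$ is \emph{transversal} if no block of any gate contains two variables of $B$. The circuit is \emph{spread} if it has a transversal set of size $3k^2$, and \emph{covered} otherwise.
\end{definition}

\begin{lemma}\label{lem:few}
Let $C$ be a covered circuit with $k$ gates and $s$-sparse blocks, and let $t=3k^3$. For every $Z\subseteq X$, at most $s^t$ patterns on $Z$ kill no gate of $C$.
\end{lemma}

\begin{proof}
Let $B$ be a maximal transversal set, so $|B|<3k^2$. At most $t$ blocks have the form $\blk(T_i,x)$ with $i\in[k]$ and $x\in B$. By maximality, every variable of $C$ lies in one of them. Suppose $\rho$ kills no gate. By Observation~\ref{obs:pattern}, $\rho$ is zero outside $\var(C)$, and on the variables of each of these blocks it agrees with one of the at most $s$ monomials of that block. These choices determine $\rho$.
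\end{proof}

\section{Reconstructing Spread Circuits (learning a subcircuit)}\label{sec:spread}

\begin{lemma}\label{lem:split}
Given a black box for $f$, we can construct in time $s^{O(k^3)}$ a list of evaluation procedures, each running in time $s^{O(k)}$, with the following property. Suppose $f$ is computed by a simple, minimal, spread circuit $T_1+\dots+T_k$ with $k\ge2$ and $s$-sparse blocks. Then one of the procedures computes $\sum_{i\in I}T_i$ at every point of $\E^X$, for some nonempty proper subset $I$ of $[k]$.
\end{lemma}

The rest of this section proves the lemma. We describe one correct procedure, and then count the choices on which it depends.

\subsection{Grouping the gates}

Let $B$ be a transversal set of size $3k^2$. Two gates $T_i,T_j$ \emph{disagree at} $x$ if $\blk(T_i,x)\ne\blk(T_j,x)$. Since the circuit is simple, some two gates disagree at each $x\in B$. Call two gates equivalent if they disagree nowhere on $B$.

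As long as some two gates disagree at between $1$ and $3k-1$ variables of $B$, delete those variables from $B$. Each step merges equivalence classes, so there are at most $k-1$ steps and $B$ stays nonempty. We end with classes $I_1,\dots,I_r$, where $r\ge2$, such that any two classes disagree at $3k$ or more variables of $B$.

Let $f_c=\sum_{i\in I_c}T_i$, which is nonzero by minimality. For $x\in B$, let $P_{c,x}$ be the common value of $\blk(T_i,x)$ for $i\in I_c$. Since $B$ is transversal, $P_{c,x}$ contains no other variable of $B$, and
\[
f_c=h_c\cdot\prod_{x\in B}P_{c,x}
\]
for a polynomial $h_c$ that is free of $B$. Define $\lambda_{c,x}=\partial_xP_{c,x}/P_{c,x}$ and $\lambda_{c,J}=\prod_{x\in J}\lambda_{c,x}$. Writing $\partial_J$ for the derivative by all variables of $J$, we get
\begin{equation}\label{eq:tensor}
\partial_Jf=\sum_{c=1}^rf_c\,\lambda_{c,J}\qquad\text{for every }J\subseteq B.
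\end{equation}

If $P=P_{c,x}$ and $P'=P_{c',x}$ are different, then
\begin{equation}\label{eq:wronskian}
P\,\partial_xP'-P'\,\partial_xP\neq0 .
\end{equation}
This is clear if one of them is $1$. Otherwise $P$ is irreducible and divides neither $P'$ nor $\partial_xP$, since the latter is nonzero and free of $x$.

\subsection{Choosing a base point}

We want a point $a$ at which all the $f_c$ and all the polynomials in \eqref{eq:wronskian} are nonzero. There are at most $k+3k^4$ of these polynomials. Each has degree at most $2n$, and each is in $\M(k,s)$ or is $2s^2$-sparse. Let $H$ be the union of the two corresponding hitting sets from Theorem~\ref{thm:hit}, and interpolate a curve of degree less than $|H|$ through $H$. Each of our polynomials is nonzero on this curve. So their product is nonzero at one of any $2n(k+3k^4)|H|+1$ parameter values. This gives an explicit set of $s^{O(k^3)}$ points that contains a suitable $a$.

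Each $P_{c,x}$ divides $f_c$, so all $\lambda_{c,x}(a)$ are defined. For $J\subseteq B$ let $\Lambda_J=(\lambda_{c,J}(a))_{c\in[r]}\in\E^r$, and write $\Lambda_x=\Lambda_{\{x\}}$. Any two coordinates are distinguished by $\Lambda_x$ for at least $3k$ variables $x\in B$. For $B'\subseteq B$ let $L(B')$ be the span of the $\Lambda_J$ with $J\subseteq B'$.

We claim that there are disjoint sets $B_1,B_2,B_3\subseteq B$, each of size at most $r-1$, with $L(B_h)=\E^r$. Build them one after another, starting each from $\emptyset$, for which $L$ is spanned by the all-ones vector. Suppose the current set $B'$ has $L(B')\ne\E^r$. Fewer than $3k$ variables have been used, so the unused $\Lambda_x$ distinguish any two coordinates. Together with the all-ones vector they therefore generate $\E^r$ as an algebra under coordinatewise multiplication. Hence $L(B')$ is not closed under multiplication by some unused $\Lambda_x$. Adding this $x$ to $B'$ increases the dimension, and the claim follows.

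Choose a family $\mathcal I$ of $r$ subsets of $B_1$, including $\emptyset$, whose vectors $\Lambda_J$ form a basis. Choose a family $\mathcal J$ of subsets of $B_2$ in the same way. Write $B_3=\{z_1,z_2,\dots\}$, and for $\beta\in\E$ put
\[
\partial_*=\sum_j\beta^{j-1}\partial_{z_j},\qquad\theta_c=\sum_j\beta^{j-1}\lambda_{c,z_j}.
\]
The vectors $\Lambda_{z_j}$ distinguish any two coordinates. So for $c\ne c'$, the difference $\theta_c(a)-\theta_{c'}(a)$ is a nonzero polynomial in $\beta$ of degree less than $k$. Any $k^3$ field elements thus include a $\beta$ for which $\theta_1(a),\dots,\theta_r(a)$ are distinct. Fix such a $\beta$.

\subsection{Evaluating a subcircuit}

Consider the $r\times r$ matrices $A=(\partial_J\partial_{J'}f)$ and $A'=(\partial_*\partial_J\partial_{J'}f)$, indexed by $J\in\mathcal I$ and $J'\in\mathcal J$. Each entry can be evaluated with $2^{O(k)}$ queries, because $\partial_xg=g|_{x=1}-g|_{x=0}$ for multilinear $g$. Let $U=(\lambda_{c,J})_{J\in\mathcal I,\,c\in[r]}$ and $V=(\lambda_{c,J'})_{J'\in\mathcal J,\,c\in[r]}$. By \eqref{eq:tensor},
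\[
A=U\,\diag(f_c)\,V^{T},\qquad A'=U\,\diag(f_c\theta_c)\,V^{T}.
\]
The matrices $U$, $V$ and $\diag(f_c)$ are invertible at $a$. Hence $\theta_1(a)$ is an eigenvalue of $A'(a)A(a)^{-1}$. It is one of at most $k$ values, which we obtain by root finding.

To evaluate $f_1$ at a point $b$, substitute $a+\tau(b-a)$ for the variables and work in the ring $R=\E[\tau]/(\tau^{n+1})$. All denominators above are units of $R$, and $U,V,A$ are invertible over $R$. The entries of $A$ and $A'$ are polynomials in $\tau$ of degree at most $n$, so we can interpolate them. Compute
\[
N=A'A^{-1}=U\,\diag(\theta_c)\,U^{-1}
\]
and its characteristic polynomial $\chi(y)=\prod_c(y-\theta_c)$. Modulo $\tau$, the value $\theta_1(a)$ is a simple root of $\chi$. Hensel lifting therefore recovers $\theta_1\in R$. Let $q(y)=\chi(y)/(y-\theta_1)$. Then $q(\theta_1)$ is a unit and $q(\theta_c)=0$ for $c\neq1$, so
\[
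q(\theta_1)^{-1}q(N)\,A=U\,\diag(f_1,0,\dots,0)\,V^{T}.
\]
The $(\emptyset,\emptyset)$ entry of this matrix is $f_1(a+\tau(b-a))$ modulo $\tau^{n+1}$. That polynomial has degree at most $n$, so we know it exactly. Its value at $\tau=1$ is $f_1(b)$.

The procedure is specified by $a$, $r$, $B_1,B_2,B_3$, $\mathcal I,\mathcal J$, $\beta$ and $\theta_1(a)$. There are $s^{O(k^3)}$ choices in all, and we list one procedure for each. A procedure that meets an undefined operation returns $0$. This proves Lemma~\ref{lem:split}, with $I=I_1$. \qed

\section{Reconstructing Covered Circuits (learning a gate)}\label{sec:covered}

This section uses the algorithm for smaller top fan-in, so we first specify it.

\begin{definition}\label{def:learner}
A \emph{$k$-learner with exponent $c_k$} receives $s$ and an oracle on a set $X$ of variables. On every oracle it either fails or outputs a minimal circuit over $\F$ in the variables $X$, with at most $k$ gates and $s^{c_k}$-sparse blocks. If the oracle computes a polynomial in $\M(k,s)$, it outputs a circuit for that polynomial.
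\end{definition}

Fix $k\ge2$ and a $(k-1)$-learner $\Learn_{k-1}$ with exponent $c_{k-1}\ge1$. Set
\begin{gather*}
t=3k^3,\qquad D=\gamma_kc_{k-1},\qquad K=4D+5,\qquad M=3\bigl(16^k(D+t)+1\bigr),\\
c_k=\max\{(K+1)c_{k-1},\;M+D+t+3\}.
\end{gather*}

\begin{lemma}\label{lem:covered}
There is an algorithm that runs in time $s^{O(k^6c_k)}$, apart from $s^{O(c_k)}$ calls to $\Learn_{k-1}$ with parameter $s$, and has the following property. Suppose its oracle $f$ is computed by a covered circuit $T_1+\dots+T_k$ with $s$-sparse blocks, and $\Delta(T_i,T_j)>K$ for all $i\ne j$. Then it outputs either $f$ as a sum of at most $s^{c_k}$ monomials, or a list of $s^{O(c_k)}$ gates that contains some $T_i$.
\end{lemma}

We prove the lemma in four steps. Throughout, $f$ is as in the statement.

\subsection{Learning a circuit of large top fan-in}\label{sec:tree}

Grow a binary tree whose nodes at depth $j$ are patterns on $\{x_1,\dots,x_j\}$, starting from the empty pattern. At a node $\rho$, run $\Learn_{k-1}$ on $f[\rho]$, and test the output against $f[\rho]$ with a hitting set for $\M(2k,s^{c_{k-1}})$. If the test passes, then $\rho$ is a leaf, and we call its circuit $C_\rho$. Otherwise both extensions of $\rho$ become its children.

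If $\rho$ kills a gate or assigns all variables, then $f[\rho]\in\M(k-1,s)$ and $\rho$ is a leaf. By Lemma~\ref{lem:few}, the tree has at most $ns^t$ internal nodes, and so at most $s^{t+2}$ leaves. (On other oracles we abort if the tree exceeds these bounds.) We obtain
\begin{equation}\label{eq:tree}
f=\sum_{\text{leaves }\rho}x^\rho\,C_\rho .
\end{equation}

If every gate of every $C_\rho$ has weight less than $M+D$, we expand \eqref{eq:tree} and output the result. It has at most $s^{t+2}\cdot k\cdot s^{M+D}\le s^{c_k}$ monomials. From now on, suppose that some leaf $\rho_0$ has a gate $U$ with $w(U)\ge M+D$.

\subsection{Learning pieces of the blocks of one gate}

Each block of $U$ has weight at most $c_{k-1}\le D$. The algorithm collects blocks of $U$ with at least two monomials until their total weight reaches $M+D$. Call this set $\cR$. Its total weight is less than $M+2D$.

A \emph{probe} is obtained by choosing a subset of $\cR$ and one monomial of each of its members. It is the corresponding pattern on the variables of the chosen members. The number of probes is
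\[
\prod_{R\in\cR}(1+\|R\|)\le\prod_{R\in\cR}\|R\|^2\le s^{2(M+2D)},
\]
so the algorithm can try them all. The remaining definitions in this subsection serve only the analysis.

Apply Lemma~\ref{lem:match}(1) to $C_{\rho_0}$ and the nonzero $T_i[\rho_0]$. It shows that $U$ is within distance $D$ of some $T_i[\rho_0]$. Renumber so that $i=1$. Then the members of $\cR$ that are blocks of $T_1[\rho_0]$ have total weight at least $M$. For a block $Q$ of $T_1$, let $R_Q$ be the product of those that divide $Q[\rho_0]$, and let $\cQ$ be the set of blocks $Q$ with $R_Q\ne1$. For $Q\in\cQ$ and $\cA\subseteq\cQ$ put
\[
W_Q=\var(R_Q),\qquad\mu(Q)=w(R_Q),\qquad W(\cA)=\bigcup_{Q\in\cA}W_Q,\qquad\mu(\cA)=\sum_{Q\in\cA}\mu(Q).
\]
By Observation~\ref{obs:pattern}, $W_Q\subseteq\var(Q)$ and $\mu(Q)\le w(Q)\le1$. Also $\mu(\cQ)\ge M$.

\begin{lemma}\label{lem:probe}
If $\cA\subseteq\cQ$ and $\mu(\cA)>t$, then some probe on $W(\cA)$ kills a gate but does not kill $T_1$. It touches no block of $T_1$ outside $\cA$.
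\end{lemma}

\begin{proof}
The monomials of $\prod_{Q\in\cA}R_Q$ give $s^{\mu(\cA)}>s^t$ probes on $W(\cA)$. By Lemma~\ref{lem:few}, one of them, $\rho$, kills a gate. The product $\prod_{Q\in\cA}R_Q$ divides the nonzero multilinear polynomial $T_1[\rho_0]$. Hence $T_1[\rho][\rho_0]=T_1[\rho_0][\rho]\ne0$. The last assertion holds because $W_Q\subseteq\var(Q)$.
\end{proof}

\subsection{Keeping the gate far from the others}

We use the following fact. A sequence of items, each of weight at most $1$ and of total weight $m$, can be cut into a prefix and a suffix that both have weight at least $(m-1)/2$. We call these its \emph{halves}.

\begin{lemma}\label{lem:separate}
Let $j\neq1$, and let $\cA\subseteq\cQ$ have $m:=\mu(\cA)\ge16D$. There is an $\cA'\subseteq\cA$ with $\mu(\cA')\ge m/16$ and the following property. If $\rho$ is a pattern on a subset of $W(\cA')$ that kills neither $T_1$ nor $T_j$, then $\Delta(T_1[\rho],T_j[\rho])>D$.
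\end{lemma}

\begin{proof}
Call $Q\in\cA$ \emph{aligned} if $W_Q$ lies inside the variable set of one block of $T_j$, and \emph{crossing} otherwise.

\smallskip\noindent\emph{Case 1: the crossing members have $\mu$-weight at least $m/2$.}
Cut them into halves $\cA'$ and $\cA''$, each of $\mu$-weight at least $m/4-1/2$. This is at least $m/16$ and greater than $D$. Let $\rho$ be as in the statement. Each $Q\in\cA''$ is untouched, so it is a block of $T_1[\rho]$. Its variables do not lie in one block of $T_j$, so by Observation~\ref{obs:pattern}(2) it does not divide $T_j[\rho]$. Hence $\delta(T_1[\rho],T_j[\rho])\ge\mu(\cA'')>D$.

\smallskip\noindent\emph{Case 2: the aligned members have $\mu$-weight at least $m/2$.}
Name the two gates $T_1,T_j$ as $G,G'$, in an order for which $\delta(G,G')>K$. For aligned $Q$, the set $W_Q$ lies in one block of $G$ and in one block of $G'$. Let $\cW$ be the set of blocks of $G$ that do not divide $G'$. Its total weight exceeds $K$. We cut twice, so as to protect a large part of $\cW$.

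First, order the aligned members so that those whose sets $W_Q$ lie in the same block of $G$ are consecutive, and cut them into halves. At most one block of $G$ meets the variable sets of both halves. So every member of $\cW$, with at most one exception of weight at most $1$, avoids one of the halves. Hence there is a half $\cA_1$ for which
\[
\cW_1=\{Y\in\cW:\var(Y)\cap W(\cA_1)=\emptyset\}
\]
has total weight greater than $(K-1)/2$.

Second, order $\cA_1$ in the same way by blocks of $G'$, and cut it into halves. At most one block of $G'$ meets the variable sets of both halves. Call it $P^*$ if it exists. Say that $Y\in\cW_1$ is \emph{safe} for a half $\mathcal H$ if no block of $G'$ other than $P^*$ both contains $\var(Y)$ and meets $W(\mathcal H)$. At most one block of $G'$ contains $\var(Y)$, so each $Y$ is safe for at least one half. Hence there is a half $\cA'$ whose safe members form a set $\cW_2$ of total weight greater than $(K-1)/4=D+1$. After the two cuts, $\mu(\cA')\ge m/8-3/4\ge m/16$.

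Let $\rho$ be as in the statement. Each $Y\in\cW_2$ is untouched, so it is a block of $G[\rho]$. Suppose it also divides $G'[\rho]$. Then it divides $P[\rho]$ for a block $P$ of $G'$ that contains $\var(Y)$. This $P$ must be touched, since otherwise $Y=P$ would divide $G'$. As $Y$ is safe, $P=P^*$. By Observation~\ref{obs:pattern}(2), all such $Y$ together have weight at most $w(P^*)\le1$. Therefore $\delta(G[\rho],G'[\rho])>D$.
\end{proof}

\subsection{Learning the full gate}

For each probe $\rho$, the algorithm runs $\Learn_{k-1}$ on $f[\rho]$. It applies Lemma~\ref{lem:factor} to the sum $F$ of each nonempty subset of the output gates. If all blocks of $F$ are $s$-sparse, it records the pair $(\rho,F)$, with $F$ written as a gate.

\begin{lemma}\label{lem:three}
There are three probes $\rho_1,\rho_2,\rho_3$ such that each $(\rho_h,T_1[\rho_h])$ is recorded, and every block of $T_1$ is touched by at most one of them.
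\end{lemma}

\begin{proof}
Since $\mu(\cQ)\ge M$ and every $\mu(Q)\le1$, we can greedily choose three disjoint subsets of $\cQ$, each of $\mu$-weight at least $16^k(D+t)$. Shrink each of them by applying Lemma~\ref{lem:separate} for $j=2,\dots,k$ in turn. The $\mu$-weight never drops below $16(D+t)$, so the lemma always applies. Its conclusion is preserved under passing to subsets.

Let $\cA_1,\cA_2,\cA_3$ be the resulting sets, and let $\rho_h$ be the probe on $W(\cA_h)$ given by Lemma~\ref{lem:probe}. It kills a gate, so $\Learn_{k-1}$ returns a circuit for $f[\rho_h]$. The polynomial $T_1[\rho_h]$ is nonzero, and it is at distance greater than $D$ from every other nonzero $T_j[\rho_h]$. By Lemma~\ref{lem:match}(2), it is the sum of a subset of the returned gates. Its blocks are $s$-sparse, so it is recorded. Finally, $\rho_h$ touches only blocks in $\cA_h$, and these three sets are disjoint.
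\end{proof}

For each triple of recorded pairs $(\rho_h,F_h)$, the algorithm forms a candidate gate. For every variable $x$ it takes the majority value among $\blk(F_1,x)$, $\blk(F_2,x)$ and $\blk(F_3,x)$. It lets $\widehat T$ be the product of the distinct blocks so obtained. It then scales $\widehat T$ so that $\widehat T[\rho_1]$ and $F_1$ have the same leading coefficient. The triple is discarded if some majority does not exist, if the blocks overlap, or if $\widehat T[\rho_1]=0$.

Consider the triple of Lemma~\ref{lem:three}. If $x$ lies in a block $Q$ of $T_1$, then at least two probes leave $Q$ untouched, so the majority value is $Q$. If $x\notin\var(T_1)$, all three values are $1$. Thus $\widehat T$ is proportional to $T_1$, and after scaling it equals $T_1$.

There are at most $(2^ks^{2(M+2D)})^3=s^{O(c_k)}$ triples. The bounds on the running time and on the number of calls follow from Theorem~\ref{thm:hit} and Lemma~\ref{lem:factor}. This proves Lemma~\ref{lem:covered}. \qed

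\section{Putting It All Together}

\subsection{Constant top fan-in}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We construct $k$-learners by induction, with $c_1=1$ and with $c_k$ as in Section~\ref{sec:covered}. The algorithm $\Learn_k(f,s)$ is as follows.
\begin{enumerate}
\item If $f=0$, return the empty circuit. Otherwise use Lemma~\ref{lem:factor} to write $f=G\cdot f'$, where $G$ is the product of the $s$-sparse blocks of $f$. Regard $f'$ as a polynomial in $X\setminus\var(G)$.
\item Generate candidate circuits for $f'$. If $k=1$, the only candidate is the constant $f'(\bar0)$. If $k\ge2$, the candidates are:
\begin{enumerate}
\item[(A)] the output of $\Learn_{k-1}(f',s^{K+1})$;
\item[(B)] $\Learn_{k'}(g,s)+\Learn_{k-k'}(f'-g,s)$, for each $1\le k'<k$ and each procedure $g$ that Lemma~\ref{lem:split} constructs from $f'$;
\item[(C)] the sparse polynomial that Lemma~\ref{lem:covered} returns on $f'$, as a single gate, or else $T+\Learn_{k-1}(f'-T,s)$ for each gate $T$ in the returned list.
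\end{enumerate}
\item Discard the candidates that are not circuits over $\F$ in $X\setminus\var(G)$ with at most $k$ gates and $s^{c_k}$-sparse factors. Test the others against $f'$ with a hitting set for $\M(2k,s^{c_k})$. Fail if none passes.
\item Take a candidate that passes. Multiply each gate by $G$, split all factors into blocks, delete sets of gates with sum zero until the circuit is minimal, and return it.
\end{enumerate}
A call that meets an undefined operation fails. Steps 3 and 4 ensure that every output has the form required by Definition~\ref{def:learner}.

\smallskip\noindent\textbf{Correctness:}
Let $f\in\M(k,s)$ be nonzero. Then $f'\in\M(k,s)$, so any candidate that passes Step 3 computes $f'$. It remains to show that one passes. For $k=1$ the polynomial $f'$ is constant, so let $k\ge2$.

If $f'\in\M(k-1,s^{K+1})$, then (A) succeeds, and its blocks have at most $s^{(K+1)c_{k-1}}\le s^{c_k}$ monomials. Assume otherwise, and write $f'=T_1+\dots+T_k$ with $s$-sparse blocks. This circuit has three properties.
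\begin{itemize}
\item It is minimal, because no gates can be deleted.
\item It is simple, because a common block would be an $s$-sparse block of $f'$.
\item Any two gates are at distance greater than $K$. Indeed, suppose $\Delta(T_i,T_j)\le K$, and let $H$ be the product of their common blocks. Then $T_i+T_j=H\cdot(T_i/H+T_j/H)$. The second factor is multilinear, is free of $\var(H)$, and has at most $2s^K\le s^{K+1}$ monomials. This would put $f'$ in $\M(k-1,s^{K+1})$.
\end{itemize}
If the circuit is spread, then by Lemma~\ref{lem:split} some $g$ computes the sum of $k'$ of the gates, with $1\le k'<k$. So (B) succeeds. If it is covered, then Lemma~\ref{lem:covered} returns either $f'$ itself or a list containing some $T_i$. Since $f'-T_i\in\M(k-1,s)$, candidate (C) succeeds.

\smallskip\noindent\textbf{Time complexity analysis:}
From the definitions, $c_k\le2^{O(k)}c_{k-1}^2$. Hence $\log c_k\le2\log c_{k-1}+O(k)$, which gives $c_k=2^{O(2^k)}$.

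Let $s^{e_k}$ bound the running time on an arbitrary oracle. The algorithm makes $s^{O(c_k)}$ recursive calls, each with parameter at most $s^{K+1}$. Each query of such a call is answered in time $s^{O(k)}$. All other work takes time $s^{O(k^6c_k)}$. Therefore
\[
e_k\le(K+1)e_{k-1}+O(k^6c_k).
\]
Since $K+1\le c_k$, we get $e_k=2^{O(2^k)}$. A field $\E$ with $s^{O(e_k)}$ elements suffices for all calls. The output has size $O(kn^2s^{c_k})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bits}]
Over $\Q$ the hitting sets have points of polynomial bit length, and rational roots can be found in deterministic polynomial time \cite{LLL82}. The remaining arithmetic in one call consists of interpolation, linear algebra, Hensel lifting, and evaluating or expanding explicit circuits. Each takes time polynomial in the bit length of its data. The recursion has depth at most $k$, so all bit lengths stay polynomial. Over finite fields we use Berlekamp's randomized or deterministic root-finding algorithm \cite{Ber70}.
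\end{proof}

\begin{remark}\label{rem:sqrt}
Suppose the characteristic is not $2$, and let $\alpha\ne0$. The polynomial $\prod_{j=1}^n(x_j+\alpha)+\prod_{j=1}^n(x_j-\alpha)$ can be evaluated from $\alpha^2$ alone. With $s=n$, its two gates are at distance $n/\log_2n$. For large $n$, Lemma~\ref{lem:match}(2) shows that every multilinear $\Spsp(2)$ circuit of polynomial size for it has exactly these gates. So a proper learner recovers $\pm\alpha$ from $\alpha^2$.
\end{remark}

\subsection{Growing top fan-in}

\begin{proof}[Proof of Theorem~\ref{thm:growing}]
We modify the recursion so that it outputs circuits with $s$-sparse blocks and any number of gates. Step 1 and the case $k=1$ are unchanged. For $k\ge2$, the candidates for $f'$ are those of (B), together with the circuit \eqref{eq:tree} obtained from the tree of Section~\ref{sec:tree}. Both use the modified algorithm recursively. We return $G$ times the first candidate over $\F$ that passes an identity test against $f'$. Every identity test, including those in Lemma~\ref{lem:factor} and in the tree, is now done by evaluation at a random point. The point $a$ in Lemma~\ref{lem:factor} is also chosen at random.

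Suppose that no random choice errs in a call whose oracle is a multilinear polynomial. If $f'\in\M(k-1,s)$, then the root of the tree is a leaf and we are done. Otherwise $f'$ has a simple and minimal circuit with $k$ gates and $s$-sparse blocks. If that circuit is spread, (B) succeeds. If it is covered, the tree has at most $s^{t+2}$ leaves and \eqref{eq:tree} computes $f'$. This bound on the tree used only Lemma~\ref{lem:few}, and no assumption on distances. Each term of \eqref{eq:tree} is multilinear, because $C_\rho$ avoids the variables on which $\rho$ is defined.

Each call makes $s^{O(k^3)}$ recursive calls, all with the same parameter $s$, and answers each of their queries in time $s^{O(k)}$. Its other work is $s^{O(k^3)}$, plus time polynomial in $s$ and linear in the size of the candidates. The recursion has depth at most $k$, so the total time is $s^{O(k^4)}$.

All tested polynomials have degree at most $2n$. By the Schwartz--Zippel lemma \cite{Sch80,Zip79} and a union bound, drawing coordinates from a sufficiently large set of size $s^{O(k^4)}$ makes the total error probability less than $0.1$. Calls made on wrong guesses in (B) may behave arbitrarily. This does no harm, since their outputs are tested by a caller whose oracle is a multilinear polynomial.
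\end{proof}

\end{document}
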